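\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\MCM}{\mathsf{MCM}}
\DeclareMathOperator{\MF}{\mathsf{MF}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\proj}{\mathsf{proj}}
\DeclareMathOperator{\fmod}{\mathsf{mod}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\cone}{\mathsf{cone}}
\DeclareMathOperator{\rad}{\mathsf{rad}}
\DeclareMathOperator{\gr}{\mathsf{gr}}
\DeclareMathOperator{\tr}{\mathsf{tr}}
\DeclareMathOperator{\str}{\mathsf{str}}
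\newcommand{\Dsg}{\mathcal{D}_{sg}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\ul}{\underline}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Relative singularity categories beyond finite type]{Classical and relative singularity categories beyond finite Cohen--Macaulay type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Summary}\end{center}

For complete Gorenstein rings of finite Cohen--Macaulay type, Kalck \& Yang proved that the singularity category and the relative singularity category of the Auslander resolution carry the same information. We drop the finiteness assumption and find the exact bound on the corank of an isolated hypersurface singularity under which this remains true. We work in characteristic zero, with equivalences linear over the ground field.

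\noindent (1) In corank at most two, the theorem holds in every dimension, whatever the representation type. In fact, the triangulated singularity category determines the singularity up to Kn\"orrer periodicity.

\noindent (2) Over $\C$, the theorem fails in every corank at least three and in every dimension in which this corank occurs. In particular, singularity categories can be triangle equivalent without being dg equivalent.

\noindent (3) In the same range, even the relative singularity category need not determine the singularity.

\section{Introduction}

Buchweitz \cite{Buc} attached to a Gorenstein ring $R$ its \emph{singularity category} $\Dsg(R)=\mathcal D^b(\fmod R)/K^b(\proj R)$ and identified it with the stable category of maximal Cohen--Macaulay modules. Suppose that $M\in\MCM(R)$ and that $A=\End_R(R\oplus M)$ has finite global dimension. Such a \emph{non-commutative resolution} gives a second invariant, the \emph{relative singularity category} $\Delta_R(A)=\mathcal D^b(\fmod A)/K^b(\proj R)$.

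The main result of Kalck's thesis \cite[Theorem 1.4]{Kal13}, obtained with Yang \cite{KY1}, compares the two. If $R$ and $R'$ have only finitely many indecomposable maximal Cohen--Macaulay modules, and $A$ and $A'$ are their Auslander algebras, then
\begin{align}\label{E:KY}
\Dsg(R)\cong\Dsg(R')\quad\Longleftrightarrow\quad\Delta_R(A)\cong\Delta_{R'}(A').
\end{align}
The singular rings satisfying this hypothesis are the simple hypersurface singularities, see \cite{Yos}. This paper studies \eqref{E:KY} without the hypothesis.

\subsection{Setup}
Let $k$ be an algebraically closed field of characteristic zero. \emph{Functors and isomorphisms of algebras are $k$-linear, unless we say otherwise.} Throughout, $(R,\gm)$ and $(R',\gm')$ are commutative complete local Gorenstein $k$-algebras with residue field $k$.

\begin{defn}
The \emph{relative Auslander singularity category} of $R$ is
\[\Delta(R)=K^b(\MCM(R))/K^b(\proj R).\]
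\end{defn}

If $R$ is $\MCM$-finite with Auslander algebra $A$, then $\MCM(R)\cong\proj A$, so $\Delta(R)\cong\Delta_R(A)$. In general, every $\Delta_R(A)$ is a full subcategory of $\Delta(R)$.

Let $S=k\llbracket x_1,\dots,x_n\rrbracket$, with maximal ideal $\gn$ and $n\geq1$. An \emph{isolated hypersurface singularity} is an algebra $R_f=S/(f)$, where $f\in\gn^2$ and $S/(\partial_1f,\dots,\partial_nf)$ is finite dimensional. Its \emph{corank} is $n$ minus the rank of the quadratic part of $f$. We call $R_f$ and $R_{f'}$ \emph{Kn\"orrer equivalent} if they become isomorphic after adding to each of $f$ and $f'$ a suitable even number of squares of new variables.

\subsection{Main results}
Consider the following statements.
\begin{itemize}
\item[(i)] There is a triangle equivalence $\Dsg(R)\cong\Dsg(R')$.
\item[(ii)] There is a triangle equivalence $\Delta(R)\cong\Delta(R')$.
\item[(iii)] $R$ and $R'$ are Kn\"orrer equivalent isolated hypersurface singularities.
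\end{itemize}
The implications (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) always hold, by known arguments which we adapt in Section \ref{S:Rel}. Our results concern the converses.

\begin{thm}\label{T:A}
Let $R$ be an isolated hypersurface singularity of corank at most two, and let $R'$ be arbitrary. Then \textup{(i)}, \textup{(ii)} and \textup{(iii)} are equivalent.
\end{thm}

Simple singularities have corank at most two, so this contains \eqref{E:KY} in characteristic zero. It also covers all reduced plane curve singularities, all normal surface double points and all isolated threefold singularities $uv=g(x,y)$. The bound on the corank is optimal for both converses.

\begin{thm}\label{T:B}
Let $k=\C$, let $c\geq3$ and let $d\geq c-1$. Among the isolated hypersurface singularities of corank $c$ and Krull dimension $d$, there are
\begin{itemize}
\item[(a)] continuum many such that any two of them satisfy \textup{(i)} but not \textup{(ii)};
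\item[(b)] two which satisfy \textup{(ii)} but not \textup{(iii)}.
\end{itemize}
\end{thm}

\begin{ex}
Let $t_1,t_2,s\in\C$ be algebraically independent over $\Q$, and let $g=\prod_{i=3}^{19}(y-ix)$. The surfaces defined by
\[z^3+(y-t_1x)(y-t_2x)\,g\quad\text{and}\quad z^3+(y-t_1x-zx^{15})(y-t_2x-szx^{15})\,g\]
satisfy (i) but not (ii). The surfaces defined by $f=x^6+y^6+z^6+t_1(xyz)^2$ and by $f+(xyz)^4$ satisfy (ii), although their Tjurina numbers differ.
\end{ex}

\begin{rem}
(a) The \emph{dg} singularity category determines an isolated hypersurface singularity up to Kn\"orrer equivalence, by Hua \& Keller \cite{HK} and Kalck \cite{Kal21}. See Booth \cite{Boo1,Boo2} for related results on derived quotients and flops. Thus (i) implies (iii) whenever $\Dsg(R)$ has a unique enhancement. Uniqueness was proved by Muro \cite{Mur} in finite type, which Takashima \cite{Tak} applied in positive characteristic. It was proved by Jasso \& Muro \cite{JM} when there is a $2\Z$-cluster tilting object. Among plane curves, these results cover the simple ones and those with only smooth branches \cite{BIKR}. Our proof of Theorem \ref{T:A} uses no uniqueness of enhancements.

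\noindent (b) By Proposition \ref{P:Model}, the singularity categories in Theorem \ref{T:B}(a) are pairwise not quasi-equivalent as dg categories. So $\Dsg(R)$ can have continuum many $\C$-linear enhancements. Kalck \cite{Kal21} points out that no triangle equivalent but dg inequivalent singularity categories were known.
\end{rem}

\subsection{Idea of the proof}
Theorem \ref{T:A} reduces to a plane curve $R$ with normalization $\tR$ and conductor $\gc$. Inside $\Dsg(R)$ we recognize first the residue field, then $\tR$, and then the subring $R/\gc$ of $\ul\End_R(\tR)=\tR/\gc$. These data determine $R$.

For Theorem \ref{T:B}, we use derivations of $\C$ to move the coefficient field of $R$ by multiples of an element $a$. If $a$ annihilates $\Dsg(R)$, then the linear structure of this category does not change. We show that all elements of large enough weight have this property. However, $\Delta(R)$ consists of \emph{filtered} matrix factorizations, and on these such an element may act non-trivially. One filtered object then detects the change of coefficient field.

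\subsection{Contents and structure}
Sections \ref{S:Rel} and \ref{S:Trace} provide the tools. Theorem \ref{T:A} is proved in Section \ref{S:Two}. Independently of this, Sections \ref{S:Field} and \ref{S:Three} prove parts (b) and (a) of Theorem \ref{T:B}, respectively. Subsection \ref{ss:Concl} states what remains open.

\section{Relative Auslander singularity categories}\label{S:Rel}

We describe $\Delta(R)$ and extract from it the invariant used in Section \ref{S:Three}. The first two subsections adapt known results. Lemma \ref{L:Hom} is essentially \cite[Lemma 3.2]{KY3}, Proposition \ref{P:Quot} follows \cite[Theorem 1.1]{KY2}, and the description by truncation in Proposition \ref{P:Model} goes back to \cite{Boo1,KY3}.

\subsection{The quotient functor}
Every finitely generated module has a finite resolution by maximal Cohen--Macaulay modules. Hence $\mathcal D^b(\fmod R)$ is the quotient of $K^b(\MCM(R))$ by the acyclic complexes, and we get a quotient functor $\pi\colon\Delta(R)\to\Dsg(R)$.

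\begin{lem}\label{L:Hom}
Let $M,N\in\MCM(R)$. Then $\Hom_{\Delta(R)}(M,N[i])$ vanishes for $i>0$, and $\pi$ maps it bijectively onto $\Hom_{\Dsg(R)}(M,N[i])$ for $i\leq0$.
\end{lem}

\begin{proof}
A morphism is a roof $M\leftarrow\cone(M\to P)[-1]\to N[i]$ with $P\in K^b(\proj R)$. We may replace $P$ by its subcomplex $P^{\geq0}$. The middle term then lies in degrees $\geq0$, so the morphism vanishes if $i>0$.

Let $Z$ be an exact complex $\Omega N\to R^m\to N$ in degrees $-2,-1,0$. It gives a triangle $\Omega N[1]\to N\to Z\to\Omega N[2]$ in $\Delta(R)$. Since $Z$ is right orthogonal to $K^b(\proj R)$, we have $\Hom_{\Delta(R)}(M,Z[i])=H^i\Hom_R(M,Z)$. This is $\ul\Hom_R(M,N)$ for $i=0$ and zero otherwise. So the canonical map $\ul\Hom_R(M,N)\to\Hom_{\Delta(R)}(M,N)$ is bijective, and Buchweitz' theorem settles the case $i=0$. For $i<0$, the triangle gives $\Hom(M,\Omega N[i+1])\cong\Hom(M,N[i])$ in both categories. We conclude by descending induction.
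\end{proof}

\begin{defn}
An object $P\in\Delta(R)$ is \emph{pure} if $\Hom(P,P[i])=0$ for $i>0$ and $\pi$ is bijective on $\Hom(P,P[i])$ for $i\leq0$.
\end{defn}

\begin{prop}\label{P:Quot}
A triangle equivalence $\Delta(R)\cong\Delta(R')$ descends to a triangle equivalence $\Dsg(R)\cong\Dsg(R')$. In particular, it preserves pure objects.
\end{prop}

\begin{proof}
It suffices to describe $\ker\pi$ intrinsically. By Lemma \ref{L:Hom} and d\'evissage, $\pi$ is bijective on $\Hom(X,Y[i])$ for fixed $X,Y$ and $i\ll0$. If $M\in\MCM(R)$ is not free, then $\Hom_{\Dsg(R)}(M,k[i])=\ul\Hom_R(\Omega^iM,k)\neq0$ for all $i\in\Z$. Therefore $\pi X=0$ if and only if, for each $Y$, we have $\Hom(X,Y[i])=0$ for $i\ll0$.
\end{proof}

\subsection{Filtered matrix factorizations}
From now on, $f$ and $f'$ define isolated hypersurface singularities. A \emph{matrix factorization} of $f$ is a $\Z/2$-graded free $S$-module $X$ of finite rank, with an odd endomorphism $Q$ such that $Q^2=f$. We also write $(\varphi,\psi)$ if $Q=\mat0\varphi\psi0$. These objects form a dg category $\MF(f)$. Its morphisms of degree $j\in\Z$ are the $S$-linear maps of parity $j$, and its differential is the supercommutator $[Q,-]$. We write $H^*(X,Y)$ for the $\Z/2$-graded cohomology, which is finite dimensional. The dg category $\MF(f)$ is quasi-equivalent to the dg singularity category of $R_f$, see \cite{Eis} and \cite[Theorem 2.49]{BRTV}. We identify $H^0\MF(f)$ with $\Dsg(R_f)$.

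We write $\boxtimes$ for the tensor product of factorizations in disjoint sets of variables. Morphism complexes are continuously homotopy equivalent over $k$ to their cohomology, so the K\"unneth formula holds for $\boxtimes$.

Define a dg category $\cw(f)$ as follows. Its objects are matrix factorizations with a finite increasing filtration $(W_m)_{m\in\Z}$ by subfactorizations with free subquotients. Its morphisms of degree $j$ are the maps $\alpha$ of parity $j$ such that
\begin{align}\label{E:W}
\alpha(W_m)\subseteq W_{m-j}\quad\text{and}\quad[Q,\alpha](W_m)\subseteq W_{m-j-1}\quad\text{for all }m.
\end{align}

\begin{prop}\label{P:Model}
There is a triangle equivalence $\Delta(R_f)\cong H^0\cw(f)$, under which $\pi$ forgets the filtration. Moreover, a quasi-equivalence $\MF(f)\simeq\MF(f')$ induces a triangle equivalence $\Delta(R_f)\cong\Delta(R_{f'})$ preserving the maximal Cohen--Macaulay modules. In particular, \textup{(iii)} implies \textup{(ii)}.
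\end{prop}

\begin{proof}
Using dg quotients, lift $\pi$ to a dg functor $\mathcal D\to\mathcal S$, where $\mathcal S\simeq\MF(f)$. Let $\mathcal M\subseteq\mathcal D$ be the full dg subcategory of maximal Cohen--Macaulay modules. By Lemma \ref{L:Hom}, the functors $\mathcal M\leftarrow\tau_{\leq0}\mathcal M\to\tau_{\leq0}\mathcal S$ are quasi-equivalences. Since $\mathcal M$ generates $\Delta(R_f)$ under shifts and cones, $\Delta(R_f)$ is the homotopy category of twisted complexes over $\tau_{\leq0}\MF(f)$, and $\pi$ is totalization. This gives the second statement. It gives the third because Kn\"orrer's equivalence \cite{Kno} is induced by the dg functor $-\boxtimes(u,v)$.

In a twisted complex $\bigoplus_mX_m[m]$ over $\tau_{\leq0}\MF(f)$, the twisting maps lower $m$. So its totalization is filtered by $W_m=\bigoplus_{l\leq m}X_l[l]$, and every object of $\cw(f)$ arises in this way. The component $X_m\to Y_l$ of a morphism of degree $j$ has degree $j+l-m$. It must vanish for $l>m-j$ and be closed for $l=m-j$. This is condition \eqref{E:W}.
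\end{proof}

\subsection{An invariant}
Let $\xi$ be an odd closed endomorphism of a matrix factorization $(Y,Q)$. Then $\mathbf Q=\mat Q\xi0Q$ makes $Y\oplus Y$ a matrix factorization. Let $U(\xi)$ be the dg algebra of its \emph{upper triangular} endomorphisms, and let $E(\xi)$ be the cohomology of $U(\xi)$. The space $E^j(\xi)$ depends only on the parity of $j$. A decomposition $(Y,\xi)=\bigoplus_i(Y_i,\xi_i)$ gives idempotents $e_i\in E^0(\xi)$.

\begin{prop}\label{P:Inv}
Assume that $\Delta(R_f)\cong\Delta(R_{f'})$. For every $\xi=\bigoplus_i\xi_i$ over $f$, there are $\xi'=\bigoplus_i\xi'_i$ over $f'$ and linear isomorphisms
\[E^j(\xi)\cong E^j(\xi'),\qquad j=0,-1,-2,\]
which respect the $e_i$ and all products within this range of degrees.
\end{prop}

\begin{proof}
Let $P\in\cw(f)$ be pure, with dg endomorphism algebra $\Gamma$. Let $\xi\in\Gamma^{-3}$ be closed, and let $X$ be the cone of $\xi\colon P[3]\to P$. We claim that
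\begin{align}\label{E:Cone}
\Hom_{\Delta(R_f)}(X,X[j])\cong E^j(\xi)\qquad\text{for }-2\leq j\leq0,
\end{align}
compatibly with products and with a given decomposition of $(P,\xi)$.

The dg endomorphism algebra of $X$ is $\mat{\Gamma}{\Gamma[-4]}{\Gamma[4]}{\Gamma}$, with differential twisted by $\xi$. Let $U_\Gamma$ be its upper triangular dg subalgebra. The quotient $\Gamma[4]$ has cohomology in degrees $\leq-4$. Hence the inclusion of $U_\Gamma$ is bijective on $H^j$ for $j\geq-2$. Forgetting the filtration gives a map of dg algebras $U_\Gamma\to U(\xi)$. By purity, the cone of $\Gamma\to\MF(f)(P,P)$ has cohomology in degrees $\geq1$. The cone of $U_\Gamma\to U(\xi)$ is built from two copies of this complex and its shift by $-4$. So $U_\Gamma\to U(\xi)$ is bijective on $H^j$ for $j\leq0$. This proves \eqref{E:Cone}.

Now let $F$ be the equivalence. Regard $Y$ as an object $P$ whose filtration jumps only at $0$. Then $P$ is pure, and so is $FP$ by Proposition \ref{P:Quot}. Let $\xi'_i$ be a cocycle representing $F(\xi_i)$, and apply \eqref{E:Cone} to $X$ and to $FX$.
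\end{proof}

\section{The Kapustin--Li trace}\label{S:Trace}

We recall the explicit form of Serre duality for matrix factorizations and derive two consequences: the invariance of the parity of the dimension, and a lower bound for the annihilator of $\Dsg(R_f)$. Lemma \ref{L:Residue} is known, cf.~\cite{Dyc}.

\subsection{Duality and parity}
For $\alpha\in H^*(X,X)$, set
\[\tr_X(\alpha)=\operatorname{Res}\begin{bmatrix}\str\bigl(\alpha\sum_{\tau\in\mathfrak S_n}\operatorname{sgn}(\tau)\,\partial_{\tau(1)}Q\cdots\partial_{\tau(n)}Q\bigr)\,dx\\ \partial_1f,\dots,\partial_nf\end{bmatrix}.\]
This vanishes on elements whose parity differs from that of $n$. The following theorem is due to Murfet \cite{Mft} and Dyckerhoff \& Murfet \cite[Theorem 3.4 and Section 5]{DM}.

\begin{thm}\label{T:KL}
The pairing $H^*(X,Y)\times H^*(Y,X)\to k$, $(\alpha,\beta)\mapsto\tr_X(\beta\alpha)$, is non-degenerate, and $\tr_X(\beta\alpha)=(-1)^{|\alpha||\beta|}\tr_Y(\alpha\beta)$.
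\end{thm}

Let $n$ be even and $a\in S$. The differential of a cone is block triangular, so $X\mapsto\tr_X(a)$ is additive on triangles. In particular,
\begin{align}\label{E:K0}
\tr_X(a)=0\quad\text{if }[X]=0\text{ in }K_0(\Dsg(R_f)).
\end{align}

For dg equivalences, the next statement is contained in \cite{Kal21}.

\begin{prop}\label{P:Parity}
If $\Dsg(R_f)$ and $\Dsg(R_{f'})$ are triangle equivalent, then the Krull dimensions of $R_f$ and $R_{f'}$ have the same parity.
\end{prop}

\begin{proof}
Suppose not, and let $G=\bigoplus_{i\in\Z}\Hom(X,X[i])$ for some $X\neq0$. Then $G$ has two non-degenerate graded symmetric traces, $\tr\colon G^0\to k$ and $\tr'\colon G^1\to k$. Choose $\zeta\in G^{-1}$ with $\tr'=\tr(\zeta\cdot-)$. For $\beta\in G^2$, we get
\[\tr'(\zeta\beta)=\tr(\zeta\cdot\zeta\beta)=-\tr(\zeta\beta\cdot\zeta)=-\tr'(\beta\zeta)=-\tr'(\zeta\beta).\]
Hence $\zeta=0$, and so $\tr'=0$. This is a contradiction.
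\end{proof}

\subsection{Annihilators}

\begin{lem}\label{L:Residue}
If $\gn$ annihilates $Y\in\Dsg(R_f)$, then $Y\in\add(k\oplus k[1])$.
\end{lem}

\begin{proof}
We may assume that the differential of $Y$ has entries in $\gn$. Let $\mathsf K$ be the Koszul complex on $x_1,\dots,x_n$. As an iterated cone of zero maps, $Y\otimes_S\mathsf K$ is a sum of copies of $Y$ and $Y[1]$. For every $Z$, the map $\Hom_S(Z,Y\otimes_S\mathsf K)\to\Hom_S(Z,Y/\gn Y)$ is a quasi-isomorphism, because $\mathsf K$ is a finite resolution of $k$. Its target is a sum of copies of $\Hom_S(Z,k)$ and its shift. Moreover, $H^0\Hom_S(Z,k)=\Hom_{\Dsg(R_f)}(Z,k)$. By Yoneda's lemma, $Y\otimes_S\mathsf K\in\add(k\oplus k[1])$.
\end{proof}

For reduced Gorenstein curves, the annihilator of the singularity category is the conductor \cite{Ese}. We need a bound in higher dimensions.

\begin{prop}\label{P:Ann}
Let $f$ be weighted homogeneous of weight $1$, where $x_i$ has weight $\omega_i\in\Q_{>0}$. Set $\rho=\sum_i(\frac12-\omega_i)$. Then every monomial $a$ of weight greater than $\rho$ annihilates $\Dsg(R_f)$.
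\end{prop}

\begin{proof}
Adding a square $w^2$ to $f$ does not change $\rho$. If $a$ is null-homotopic on $X\boxtimes(w,w)$, then setting $w=0$ shows that it is null-homotopic on $X$. So we may assume that $n$ is even.

Filter $S$ and $R_f$ by weight, so that $\gr S=k[x]$ and $\gr R_f=k[x]/(f)$. Call a filtration of a module $L$ \emph{good} if it is the image of the filtration of a finite filtered free module $P$ under a surjection. The kernel $L'$ then inherits a good filtration by the Artin--Rees lemma, and $0\to\gr L'\to\gr P\to\gr L\to0$ is exact. Every filtered endomorphism of $L$ lifts to a filtered endomorphism of $P$, and hence induces one of $L'$.

Let $M\in\MCM(R_f)$. The good filtration $F^\lambda M=F^\lambda S\cdot M$ is preserved by \emph{all} endomorphisms of $M$. Apply the construction above $n-1$ times over $R_f$. We obtain a filtered module $N$, stably isomorphic to $\Omega^{n-1}M$, such that $\gr N$ is maximal Cohen--Macaulay over $\gr R_f$. Since $\Omega$ is an autoequivalence of the stable category, every stable endomorphism of $N$ has a filtered representative.

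Apply the construction once more, now over $S$, to get $0\to P_1\xrightarrow{\varphi}P_0\to N\to0$. As $\gr N$ has projective dimension at most one over $\gr S$, the module $\gr P_1$ is free. Hence $P_1$ is filtered free. Multiplication by $f$ defines $\psi\colon P_0\to P_1$, which raises the filtration by $1$. The factorization $X=(\varphi,\psi)$ represents $N$, and every class in $H^0(X,X)$ has a filtered representative $\alpha$.

In filtered bases, the product $\alpha\,\partial_{\tau(1)}Q\cdots\partial_{\tau(n)}Q$ raises the filtration by $\frac n2-\sum_i\omega_i=\rho$. So its supertrace lies in $F^\rho S$. The socle of the Jacobian algebra has weight $2\rho$, hence $aF^\rho S\subseteq(\partial_1f,\dots,\partial_nf)$. It follows that $\tr_X(a\alpha)=0$ for all $\alpha$. By Theorem \ref{T:KL}, $a$ annihilates $N$, and therefore $M$, in the stable category.
\end{proof}

\section{Singularities of corank at most two}\label{S:Two}

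We first reconstruct a plane curve from its singularity category, using only the linear structure of that category. This stronger form allows us to deduce the even dimensional case by adding a square.

\subsection{Plane curves}

\begin{lem}\label{L:Cones}
Let $F$ be an additive equivalence between Krull--Schmidt triangulated categories. If $X$ is indecomposable and $\alpha\colon X\to Y$ is non-zero, then $F(\cone\alpha)\cong\cone(F\alpha)$.
\end{lem}

\begin{proof}
In a triangle $X\xrightarrow{\alpha}Y\xrightarrow{\beta}Z\xrightarrow{\gamma}X[1]$, the map $\gamma$ is not a split epimorphism, so it lies in the radical. If $\epsilon\in\End(Z)$ satisfies $\epsilon\beta=\beta$, then $1-\epsilon$ factors through $\gamma$, and so $\epsilon$ is invertible. Thus $\beta$ is a left minimal weak cokernel of $\alpha$. This determines $Z$ in additive terms.
\end{proof}

\begin{thm}\label{T:Curves}
Let $R$ be a reduced plane curve singularity, and let $R'=R_{f'}$ be an isolated hypersurface singularity in an even number $n$ of variables. Suppose that there is a linear equivalence $F\colon\Dsg(R)\to\Dsg(R')$, not necessarily triangulated. Then $R$ and $R'$ are Kn\"orrer equivalent.
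\end{thm}

\begin{proof}
By the splitting lemma and Kn\"orrer periodicity, we may assume that $f'=x_1x_2$ or that the quadratic part of $f'$ has rank at most one. The same alternative holds for $R$. For the node, all indecomposable objects have endomorphism ring $k$. In general, $H^*(k,k)$ is the Clifford algebra of the quadratic part, see \cite{Dyc}. So in the second case $\End(k)$ is local of dimension $2^{n-1}\geq2$. Hence either both rings are nodes or neither is. We assume the latter.

\smallskip\noindent\emph{Step 1: the residue field.}
Let $V=k\llbracket t\rrbracket$ be the normalization of a branch of $R$. There is a triangle $V\xrightarrow{t}V\to k\to V[1]$ in $\Dsg(R)$, so $[k]=0$ in $K_0$. The object $V$ is indecomposable, and $t\neq0$ because $k$ is indecomposable. Since $\gm\cong k[-1]$, Lemma \ref{L:Cones} shows that $Y=F(\gm)$ is the cone of an endomorphism. By \eqref{E:K0}, $\tr_Y(a)=0$ for all $a\in\gm'$.

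Now $\End(Y)\cong k[\epsilon]/(\epsilon^2)$, and $\tr_Y(\epsilon)\neq0$ by Theorem \ref{T:KL}. Each $a\in\gm'$ acts on $Y$ nilpotently, hence as a multiple of $\epsilon$, hence as zero. By Lemma \ref{L:Residue}, $Y$ is a shift of $k$. Comparing endomorphism rings gives $n=2$. After composing $F$ with a shift, we may assume that $F(\gm)\cong\gm'$.

\smallskip\noindent\emph{Step 2: the normalization.}
Let $\gc=R:\tR$ and $\delta=\dim_k\tR/R$. As $R$ is Gorenstein, $\dim_kR/\gc=\delta$. For fractional ideals $M$ and $N$, we have
\[\ul\Hom_R(M,N)=(N:M)/N(R:M).\]
In particular, $\ul\End_R(\tR)=\tR/\gc$. Any fractional ideal is isomorphic to one with $R\subseteq M\subseteq\tR$, and then $\gc\subseteq M(R:M)\subseteq M:M\subseteq M$. Therefore
\begin{align}\label{E:Max}
\dim_k\ul\End_R(M)\leq2\delta,\quad\text{with equality if and only if }M\cong\tR.
\end{align}

Let $\mathcal F$ be the smallest class of objects of $\Dsg(R)$ which is closed under isomorphisms, contains $\gm$, and contains the cone of every non-zero morphism $\gm\to M$ with $M\in\mathcal F$. Let $M$ be a fractional ideal and $u\in(M:\gm)\setminus M$. The pushout of $0\to\gm\to R\to k\to0$ along $u\colon\gm\to M$ is $M+Ru$, so $\cone(u)\cong M+Ru$. Hence all members of $\mathcal F$ are represented by fractional ideals.

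We claim that $\tR\in\mathcal F$. Let $\gm\subseteq M\subseteq\rad\tR$. Then $M$ is not free, since $M=Ru$ would give $u^{-1}\in R:\gm=\gm:\gm\subseteq\tR$. So $M(R:M)\subseteq\gm$, and thus $M(R:\gm)\subseteq R:(R:M)=M$. It follows that every $u\in(M:\gm)\setminus M$ is non-zero in $\ul\Hom_R(\gm,M)$. A composition series of $(\rad\tR)/\gm$ now shows that $\tR\cong\rad\tR$ lies in $\mathcal F$.

By Lemma \ref{L:Cones}, $F$ identifies $\mathcal F$ with its analogue for $R'$. So \eqref{E:Max} gives $\delta=\delta'$ and $F(\tR)\cong\tR'$. We obtain an isomorphism of algebras $\Psi\colon\tR/\gc\to\tR'/\gc'$.

\smallskip\noindent\emph{Step 3: the centre.}
Let $\eta$ be a natural endomorphism of the identity functor of $\Dsg(R)$. We claim that $\eta_{\tR}\in(R:\gm)/\gc$. Choose $R=M_0\subset\dots\subset M_\delta=\tR$ with simple quotients, and let $b_i\in M_i:M_i$ represent $\eta_{M_i}$. Naturality for the inclusions gives $b_{i+1}-b_i\in M_{i+1}(R:M_i)$. This module lies in $R:\gm$, because $\gm M_{i+1}\subseteq M_i$. Since $b_0\in R$, the claim follows.

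\smallskip\noindent\emph{Step 4: the subring.}
We have $[\tR]=\delta[k]=0$ in $K_0$. By \eqref{E:K0}, $\tr_{\tR}$ vanishes on $R/\gc$. This subring has half the dimension of $\tR/\gc$, so it is its own orthogonal complement for the trace form. The same holds for $R'$.

By Theorem \ref{T:KL}, there are unique $\epsilon_X\in\End(X)$ such that $\tr_{FX}(F\alpha)=\tr_X(\epsilon_X\alpha)$ for all $\alpha\in\End(X)$. They are natural in $X$, because both traces are symmetric. Let $a\in\gm$ and $a'\in R'$. Multiplication by $a'$ is also natural, so Step 3 gives $\epsilon_{\tR}\Psi^{-1}(a')\in(R:\gm)/\gc$. Multiplying by $a$, we land in $R/\gc$. Hence
\[\tr_{\tR'}\bigl(a'\,\Psi(a)\bigr)=\tr_{\tR}\bigl(\epsilon_{\tR}\Psi^{-1}(a')\,a\bigr)=0.\]
Thus $\Psi(a)\in R'/\gc'$. By dimension, $\Psi(R/\gc)=R'/\gc'$.

Finally, $\tR/\gc$ is a product of non-zero rings $k\llbracket t\rrbracket/(t^{c_i})$, one for each branch, and similarly for $R'$. So $\Psi$ lifts to an isomorphism $\tR\to\tR'$. The preimages of $R/\gc$ and $R'/\gc'$ are $R$ and $R'$. Therefore $R\cong R'$.
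\end{proof}

\subsection{Adding a square}

\begin{lem}\label{L:Square}
A triangle equivalence $\Dsg(R_f)\cong\Dsg(R_{f'})$ gives rise to a linear equivalence $\Dsg(R_{f+w^2})\cong\Dsg(R_{f'+w^2})$.
\end{lem}

\begin{proof}
Let $\mathcal H(f)$ be the linear category of matrix factorizations with morphism spaces $H^*(X,Y)$, the grading being forgotten. The factorization $(w,w)$ has cohomology algebra $k\oplus k\zeta$, with $\zeta$ odd and $\zeta^2=-1$. By the K\"unneth formula, $X\mapsto X\boxtimes(w,w)$ and $\alpha\mapsto\alpha\otimes\zeta^{|\alpha|}$, with $|\alpha|\in\{0,1\}$, define a fully faithful functor $\mathcal H(f)\to\Dsg(R_{f+w^2})$. Every object is a direct summand of one in the image \cite[12.3 and 12.4]{Yos}. So $\Dsg(R_{f+w^2})$ is the idempotent completion of $\mathcal H(f)$.

Consider the $\Z$-graded category with morphisms $\bigoplus_i\Hom(X,Y[i])$. Periodicity gives a central unit $u$ of degree $2$, and setting $u=1$ yields $\mathcal H(f)$. A triangle equivalence induces an equivalence $F$ of graded categories. Then $F(u)=\epsilon u'$, where $u'$ is the periodicity of $f'$ and $\epsilon$ is a central unit of degree $0$.

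Fix a square root of each element of $k^\times$. These choices determine a square root $r_X$ of $\epsilon_X$ which is a polynomial in $\epsilon_X$. We have $r_{X\oplus Y}=r_X\oplus r_Y$, so $r$ is central. The equivalence sending $\alpha$ of degree $i$ to $r^{-i}F(\alpha)$ maps $u$ to $u'$. Hence $\mathcal H(f)\cong\mathcal H(f')$.
\end{proof}

\subsection{Proof of Theorem \ref{T:A}}
By Propositions \ref{P:Quot} and \ref{P:Model}, it remains to show that (i) implies (iii). Write $R=R_f$. By (i), $\Dsg(R')$ is non-zero, Hom-finite and $2$-periodic. By results of Auslander and Gulliksen, $R'=R_{f'}$ is an isolated hypersurface singularity, see \cite[Section 2]{Kal21}. The two dimensions have the same parity by Proposition \ref{P:Parity}.

If they are odd, then $R$ is Kn\"orrer equivalent to a plane curve by the splitting lemma, and Theorem \ref{T:Curves} applies. If they are even, then Lemma \ref{L:Square} and Theorem \ref{T:Curves} show that $f+w^2$ and $f'+w^2$ define Kn\"orrer equivalent singularities. Adding squares does not change the Tjurina algebra $S/(f,\partial_1f,\dots,\partial_nf)$. So $f$ and $f'$ have isomorphic Tjurina algebras. After adding an even number of squares to one of them, they have the same number of variables. The formal Mather--Yau theorem \cite[Proposition 2.1]{GP} says that the resulting hypersurface rings are then isomorphic. \qed

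\begin{cor}
Let $R$ be as in Theorem \ref{T:A} and assume \textup{(i)}. For every non-commutative resolution $A$ of $R$, there is a non-commutative resolution $A'$ of $R'$ with $\Delta_R(A)\cong\Delta_{R'}(A')$.
\end{cor}

\begin{proof}
Let $A=\End_R(R\oplus M)$. By (iii) and Proposition \ref{P:Model}, some equivalence $\Delta(R)\cong\Delta(R')$ sends $M$ to a maximal Cohen--Macaulay module $M'$. Set $A'=\End_{R'}(R'\oplus M')$. Finite global dimension of $A$ means the following: starting from any object of $\Dsg(R)$ and repeatedly taking the cocone of a right $\add M$-approximation, one reaches $\add M$. This property passes to $M'$. Finally, $\Delta_R(A)$ is the triangulated subcategory of $\Delta(R)$ generated by $\add M$, and likewise for $A'$.
\end{proof}

\section{Changing the coefficient field}\label{S:Field}

From now on, $k=\C$. This section constructs the equivalences in Theorem \ref{T:B}. Derivations of a transcendental extension of the ground field were used by Rizzardo \& Van den Bergh \cite{RV} to produce non-unique enhancements, see also \cite{RSV}. Here we use derivations of the ground field itself. They act on $S$, and on matrices over $S$, through the coefficients.

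\subsection{The construction}
Let $D_1,D_2$ be derivations of $\C$, let $a\in\gn$ and let $s\in\C$. For $h\in S$, set
\begin{align}\label{E:Sigma}
\sigma(h)=\sum_{i,j\geq0}\frac{a^i(sa)^j}{i!\,j!}\,D_1^iD_2^j(h).
\end{align}
By the Leibniz rule, $\sigma$ is a ring homomorphism. It induces the identity on $\gr_{\gn}S$, so it is bijective. It fixes power series with rational coefficients, but it need not be $\C$-linear. Since $\sigma f\equiv f\bmod\gn^3$, the isolated singularities $R_f$ and $R_{\sigma f}$ have the same dimension and corank.

\begin{lem}\label{L:Twist}
If $a$ annihilates $\Dsg(R_f)$, then there is a $\C$-linear triangle equivalence $\Dsg(R_f)\cong\Dsg(R_{\sigma f})$. If $a$ annihilates $H^0\cw(f)$, then there is a $\C$-linear triangle equivalence $\Delta(R_f)\cong\Delta(R_{\sigma f})$.
\end{lem}

\begin{proof}
Applying $\sigma$ to all matrices gives $\Q$-linear dg equivalences $\MF(f)\to\MF(\sigma f)$ and $\cw(f)\to\cw(\sigma f)$. Let $\lambda\in\C$. By \eqref{E:Sigma}, $\lambda-\sigma^{-1}(\lambda)\in aS$. So for a morphism $\alpha$ in the homotopy category concerned, we have $\sigma(\lambda\alpha)=\sigma(\sigma^{-1}(\lambda)\alpha)=\lambda\,\sigma(\alpha)$.
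\end{proof}

\begin{lem}\label{L:Df}
For every derivation $D$ of $\C$, the element $Df$ annihilates $H^0\cw(f)$.
\end{lem}

\begin{proof}
Choose a basis adapted to the filtration. Then $DQ$ preserves the filtration, and differentiating $Q^2=f$ gives $[Q,DQ]=Df$. By \eqref{E:W}, $DQ$ is a morphism of degree $-1$ in $\cw(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:B}(b)}
Here and in the next section, we use the variables $x,y,z,v_1,\dots,v_{c-3},w_1,\dots,w_{d+1-c}$, and we set
\[q=\sum_lv_l^4+\sum_lw_l^2.\]
Let $t$ be transcendental, let $a=(xyz)^2$ and let $f=x^6+y^6+z^6+ta+q$. Choose $D_1$ with $D_1t=1$, and take $s=0$. Then $a=D_1f$ and $\sigma f=f+a^2$. By Lemmas \ref{L:Twist} and \ref{L:Df}, the rings $R_f$ and $R_{f+a^2}$ satisfy (ii).

For $t=0$, the singularity is isolated and $a^2$ spans the socle of the Jacobian algebra. These are open conditions defined over $\Q$, so they hold for our $t$. By Euler's formula, the Tjurina ideal of $f$ is its Jacobian ideal $J$, and the Tjurina ideal of $f+a^2$ contains $a^2$. The ideal of lowest weight forms of the latter therefore contains $J+(a^2)\supsetneq J$. So $f+a^2$ has a smaller Tjurina number than $f$, and (iii) fails. \qed

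\section{Classical vs.\ relative singularity categories in corank at least three}\label{S:Three}

We define a family of singularities with constant singularity category. We then compute the invariant of Proposition \ref{P:Inv} for one test object, and use it to separate the relative singularity categories.

\subsection{The family}
Let $t_1,t_2\in\C$ be algebraically independent over $\Q$, and let $t_i=i$ for $3\leq i\leq19$. Set
\[\ell_i=y-t_ix,\qquad f=\ell_1\cdots\ell_{19}+z^3+q,\qquad b=zv_1\cdots v_{c-3},\qquad a=bx^{14}.\]
Choose derivations with $D_i(t_j)=\delta_{ij}$ for $i,j\in\{1,2\}$. For $s\in\C$, let $\sigma_s$ be the automorphism \eqref{E:Sigma}. With $s_1=1$, $s_2=s$ and $s_i=0$ for $i\geq3$, we have
\[f_s:=\sigma_s(f)=\prod_{i=1}^{19}\bigl(y-t_ix-s_ibx^{15}\bigr)+z^3+q.\]
In the notation of Proposition \ref{P:Ann}, $\rho=\frac{17}{19}+\frac16+\frac{c-3}4$. The weight of $a$ is $\frac{14}{19}+\frac13+\frac{c-3}4=\rho+\frac1{114}$. So $a$ annihilates $\Dsg(R_f)$, and Lemma \ref{L:Twist} gives triangle equivalences
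\begin{align}\label{E:Const}
\Dsg(R_{f_s})\cong\Dsg(R_f)\qquad\text{for all }s\in\C.
\end{align}

\subsection{The test object}
The \emph{supercentre} of a $\Z/2$-graded algebra is spanned by the homogeneous elements which supercommute with all elements. The supercentre of a graded tensor product is the tensor product of the supercentres. Our test object has three tensor factors.

\smallskip\noindent\emph{The factor for $z^3$.}
Let $K=(z,z^2)$, with differential $Q$. Consider the odd endomorphisms $\chi=\mat01{-z}0$ and $h=\mat0010$. Then $H^*(K,K)=\C\oplus\C\chi$, and
\[[Q,\chi]=0,\qquad\chi^2=-z,\qquad[Q,h]=z,\qquad[\chi,h]=1.\]
The complex $U(\chi)$ is an extension of its diagonal part by its upper right corner. The connecting map $H^*(K,K)^2\to H^*(K,K)$ has image $\C\chi$. It follows that $E(\chi)$ has a basis given by the cocycles
\[1,\qquad\nu=\mat0100,\qquad\chi_1=\mat\chi h00,\qquad\chi_2=\mat0h0\chi.\]
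We have $\chi_1\chi_2=\nu$ and $\chi_2\chi_1=0$. The boundaries of $\mat h000$ and $\mat000h$ are $\nu-\chi_1^2$ and $\nu-\chi_2^2$, and their sum is $z+\nu$. So in $E(\chi)$ we have $z=-\nu$, and the matrix of supercommutators $[\chi_i,\chi_j]$ is $\mat2112\nu$. Hence the supercentre of $E(\chi)$ is $\C[z]/(z^2)$.

\smallskip\noindent\emph{The factor for $q$.}
Let $N$ be the tensor product of the factorizations $(v_l^2,v_l^2)$ and $(w_l,w_l)$. Their cohomology algebras are $\C[v_l]/(v_l^2)\otimes\mathit{Cl}$ and $\mathit{Cl}$, respectively. Here $\mathit{Cl}=\C\oplus\C\zeta$, with $\zeta$ odd and $\zeta^2=-1$, has supercentre $\C$. So $C=E(\chi)\otimes H^*(N,N)$ has supercentre
\[B=\C[z,v_1,\dots,v_{c-3}]/(z^2,v_1^2,\dots,v_{c-3}^2).\]
The element $b$ spans the socle of $B$.

\smallskip\noindent\emph{The factor for the curve.}
We use the cluster tilting object of \cite{BIKR}. Let $O=\C\llbracket x,y\rrbracket$. For $0\leq i\leq19$, set $p_i=\ell_1\cdots\ell_i$, $r_i=\ell_{i+1}\cdots\ell_{19}$ and $M_i=(p_i,r_i)$. Let $\Lambda=\bigoplus_{i,j}H^*(M_i,M_j)$. For $i\leq j$, the elements $p_i$ and $r_j$ are coprime. It follows that all odd cocycles between $M_i$ and $M_j$ are boundaries, and that
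\[H^0(M_i,M_j)\cong O/(p_i,r_j)\cong H^0(M_j,M_i).\]
The generators $\gamma_{ji}$ and $\gamma_{ij}$ have components $1$ and $p_j/p_i$, in opposite orders. Both of their composites are multiplication by $p_j/p_i$.

The centre of $\Lambda$ is the image of $O$. Indeed, a central element is a family $g_i\in O/(p_i,r_i)$ with $g_{i+1}\equiv g_i\bmod(p_i,r_{i+1})$. If $g\in O$ represents $g_0,\dots,g_i$, then after adding a multiple of $p_i$ it also represents $g_{i+1}$.

\smallskip
Now let $\xi_i=\chi\boxtimes1\boxtimes1$, acting on the factorization $K\boxtimes N\boxtimes M_i$ of $f$. Set $\xi=\bigoplus_i\xi_i$. By the K\"unneth formula, $E:=E(\xi)=C\otimes\Lambda$.

\begin{lem}\label{L:Der}
The supercentre $Z$ of $E$ is the image of $S$. In particular, it is even. Let $\theta$ be a derivation of the ring $E^0$, not necessarily $\C$-linear, with $\theta(Z)\subseteq Z$ and $\theta(e_i)=0$ for all $i$. Then the following statements hold.
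\begin{itemize}
\item[(a)] $\theta(b)\in bZ$.
\item[(b)] For $1\leq i\leq19$, every element of $S$ representing $\theta(\ell_i)$ lies in the ideal $\ga_i$ generated by $\ell_i$, $x^{18}$, $z^2$, all $v_l^2$ and all $w_l$.
\end{itemize}
\end{lem}

\begin{proof}
The first statement follows from the computations above, which also show that $Z$ is free over $B$. From $z^2=0$ we get $z\theta(z)=0$, so $\theta(z)\in zZ$. The same holds for each $v_l$. This proves (a).

For (b), write $\gamma=\gamma_{i,i-1}$ and $\gamma'=\gamma_{i-1,i}$. Since $\theta$ kills the idempotents, $\theta(\gamma)=u\gamma$ and $\theta(\gamma')=u'\gamma'$ for some $u,u'\in C^0\otimes O$. These elements commute with $\gamma$ and $\gamma'$. Let $g\in B\otimes O$ represent $\theta(\ell_i)$. Applying $\theta$ to $\gamma\gamma'=\ell_ie_i$ and $\gamma'\gamma=\ell_ie_{i-1}$, we find
\[g-(u+u')\ell_i\in C^0\otimes\bigl((p_{i-1}\ell_i,\,r_i)\cap(p_{i-1},\,\ell_ir_i)\bigr).\]
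Suppose that $\alpha p_{i-1}\ell_i+\beta r_i$ lies in $(p_{i-1},\ell_ir_i)$. As $p_{i-1}$ and $r_i$ are coprime, $\beta\in(p_{i-1},\ell_i)$. So the intersection is contained in $(\ell_i,p_{i-1}r_i)=(\ell_i,x^{18})$. Hence $g$ lies in $C^0\otimes(\ell_i,x^{18})$, and thus in $B\otimes(\ell_i,x^{18})$.
\end{proof}

\subsection{Separating the relative singularity categories}

\begin{prop}\label{P:Key}
Let $D$ be a derivation of $\C$ with $Dt_1=Dt_2=0$. Let $R_{f'}$ be an isolated hypersurface singularity with $Df'=0$. If $\Delta(R_{f_s})\cong\Delta(R_{f'})$, then $Ds=0$.
\end{prop}

\begin{proof}
Let $E_s=E(\sigma_s\xi)$. Then $\sigma_s$ induces a ring isomorphism $E\to E_s$ which is semilinear over $S$. So Lemma \ref{L:Der} holds for $E_s$, with $\sigma_s(\ell_i)$ and $\sigma_s(\ga_i)$ in place of $\ell_i$ and $\ga_i$. Proposition \ref{P:Inv} gives $\xi'$ over $f'$ and identifications $E_s^j\cong E^j(\xi')$ for $j=0,-1,-2$.

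\smallskip\noindent\emph{Step 1: $D$ extends to $E_s^0$.}
Let $\mathbf Q$ be the upper triangular matrix attached to $\xi'$. Differentiating $\mathbf Q^2=f'$ shows that $D\mathbf Q$ is an odd cocycle of $U(\xi')$. For any cocycle $\alpha$, differentiating $[\mathbf Q,\alpha]=0$ gives $[D\mathbf Q,\alpha]=-[\mathbf Q,D\alpha]$. So the class of $D\mathbf Q$ in degree $-1$ supercommutes with all classes of degrees $0$ and $-1$. It corresponds to an odd element of the supercentre of $E_s$, and is therefore zero.

Write $D\mathbf Q=[\mathbf Q,\eta]$ with $\eta\in U(\xi')$ even. We may replace $\eta$ by $\sum_ie_i\eta e_i$. Then $\alpha\mapsto D\alpha+[\eta,\alpha]$ is a derivation which kills $\mathbf Q$ and the $e_i$. It passes to cohomology. Transporting it, we get additive maps $\theta$ on $E_s^0$ and $E_s^{-1}$ satisfying the Leibniz rule, with $\theta(e_i)=0$ and $\theta(\lambda)=D\lambda$ for $\lambda\in\C$. By the Leibniz rule, $\theta$ preserves the supercentre.

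\smallskip\noindent\emph{Step 2: comparing coefficients.}
By Lemma \ref{L:Der}, there are $X,Y,T\in S$ such that $X$, $Y$ and $bT$ represent $\theta(x)$, $\theta(y)$ and $\theta(b)$. Part (b) of that lemma gives
\begin{align}\label{E:Rel}
Y-t_iX-s_ibx^{14}(15X+xT)-D(s_i)\,bx^{15}=0
\end{align}
in the ring $S/\sigma_s(\ga_i)=B[x]/(x^{18})$, where $y=t_ix+s_ibx^{15}$.

For $G\in S$, let $G_0$, $G_x$ and $G_y$ be its coefficients of $1$, $x$ and $y$. Consider the image of $G$ in $B[x]/(x^{18})$. Its coefficient of $x$ is $G_x+t_iG_y$. Since $b$ lies in the socle of $B$, its coefficient of $bx^{15}$ is $\Pi_G(t_i)+s_iG_y$. Here $\Pi_G$ is a polynomial of degree at most $15$ which does not depend on $i$.

The coefficient of $x$ in \eqref{E:Rel} gives $Y_x+t_i(Y_y-X_x)-t_i^2X_y=0$ for all $i$. Hence $X_y=0$. The coefficient of $bx^{15}$ then gives
\[\Pi_Y(t_i)-t_i\,\Pi_X(t_i)+\lambda s_i=D(s_i),\qquad\text{where }\lambda=Y_y-15X_x-T_0.\]
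The polynomial $\Pi_Y(t)-t\,\Pi_X(t)$ has degree at most $16$. It vanishes at the $17$ points $t_3,\dots,t_{19}$, so it is zero. Taking $i=1$ gives $\lambda=0$. Taking $i=2$ gives $Ds=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}(a)]
Let $s$ run through $0$ and the elements of a transcendence basis of $\C$ over $\Q(t_1,t_2)$. This set has the cardinality of the continuum. The rings $R_{f_s}$ have corank $c$ and dimension $d$, and any two of them satisfy (i) by \eqref{E:Const}. Let $s\neq s'$, say with $s\neq0$. There is a derivation $D$ of $\C$ with $Ds=1$ which kills $t_1$, $t_2$ and $s'$, and hence $f_{s'}$. By Proposition \ref{P:Key}, $\Delta(R_{f_s})$ and $\Delta(R_{f_{s'}})$ are not triangle equivalent.
\end{proof}

\subsection{Concluding remarks}\label{ss:Concl}
The equivalences in Theorem \ref{T:B} come from isomorphisms of abstract rings which are not $\C$-linear. So linearity is essential in the negative statements, and the construction needs transcendental elements in the ground field. We do not know whether there are such examples over $\overline\Q$, or examples which are not isomorphic as abstract rings.

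Theorem \ref{T:B}(a) concerns the category $\Delta(R)$. It does not decide the analogous question for a non-commutative resolution $A$ in corank at least three. We also leave open whether (i) implies (ii) for Gorenstein rings which are not hypersurfaces, and whether Theorem \ref{T:A} holds in positive characteristic.

\begin{thebibliography}{99}
\bibitem{BRTV} A.~Blanc, M.~Robalo, B.~To\"en, G.~Vezzosi, \emph{Motivic realizations of singularity categories and vanishing cycles}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{Boo1} M.~Booth, \emph{Singularity categories via the derived quotient}, arXiv:2003.05439.
\bibitem{Boo2} M.~Booth, \emph{On the classification of threefold flops}, arXiv:2610.24864.
\bibitem{Buc} R.-O.~Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Math. Surveys Monogr. 262, AMS, 2021.
\bibitem{BIKR} I.~Burban, O.~Iyama, B.~Keller, I.~Reiten, \emph{Cluster tilting for one-dimensional hypersurface singularities}, Adv. Math. 217 (2008).
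\bibitem{Dyc} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).
\bibitem{DM} T.~Dyckerhoff, D.~Murfet, \emph{The Kapustin--Li formula revisited}, arXiv:1004.0687.
\bibitem{Eis} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).
\bibitem{Ese} \"O.~Esentepe, \emph{The cohomology annihilator of a curve singularity}, arXiv:1807.05471.
\bibitem{GP} G.-M.~Greuel, T.~H.~Pham, \emph{Mather--Yau theorem in positive characteristic}, J. Algebraic Geom. 26 (2017).
\bibitem{HK} Z.~Hua, B.~Keller, \emph{Cluster categories and rational curves}, arXiv:1810.00749.
\bibitem{JM} G.~Jasso, F.~Muro, \emph{The derived Auslander--Iyama correspondence}, with an appendix by B.~Keller, arXiv:2208.14413.
\bibitem{Kal13} M.~Kalck, \emph{Relative singularity categories}, dissertation, Bonn, 2013, arXiv:1709.04753.
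\bibitem{Kal21} M.~Kalck, \emph{Classifying dg-categories of matrix factorizations}, arXiv:2108.03292.
\bibitem{KY1} M.~Kalck, D.~Yang, \emph{Relative singularity categories I: Auslander resolutions}, Adv. Math. 301 (2016).
\bibitem{KY2} M.~Kalck, D.~Yang, \emph{Relative singularity categories II: DG models}, arXiv:1803.08192.
\bibitem{KY3} M.~Kalck, D.~Yang, \emph{Relative singularity categories III: Cluster resolutions}, arXiv:2006.09733.
\bibitem{Kno} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).
\bibitem{Mft} D.~Murfet, \emph{Residues and duality for singularity categories of isolated Gorenstein singularities}, Compos. Math. 149 (2013).
\bibitem{Mur} F.~Muro, \emph{Enhanced finite triangulated categories}, J. Inst. Math. Jussieu 21 (2022).
\bibitem{RSV} A.~Rizzardo, J.~Symons, M.~Van den Bergh, \emph{New examples of non-unique enhancements for triangulated categories}, arXiv:2603.25117.
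\bibitem{RV} A.~Rizzardo, M.~Van den Bergh, \emph{A note on non-unique enhancements}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem{Tak} Y.~Takashima, \emph{Singularity categories of simple singularities in positive characteristic}, arXiv:2608.27738.
\bibitem{Yos} Y.~Yoshino, \emph{Cohen--Macaulay modules over Cohen--Macaulay rings}, London Math. Soc. Lecture Note Ser. 146, Cambridge University Press, 1990.
\end{thebibliography}

\end{document}
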